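\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{M\"obius correlations and twin primes in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove the two-point Chowla conjecture in $\F_q[t]$, with a
power saving, for every even $q$, including $q=2$. We deduce the twin prime
conjecture in $\F_q[t]$, with the Hardy--Littlewood asymptotic and an arbitrary
non-zero difference, for every sufficiently large even $q$. The starting point
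is to write the M\"obius function as a product of Gauss sums of quadratic
functions with values in $\Z/4\Z$. A reciprocity law then turns this product
into a Kloosterman phase.
\end{abstract}

\maketitle

\section{Introduction}

The twin prime conjecture and Chowla's conjecture both assert that the
factorizations of $f$ and $f+h$ are independent, apart from congruence
obstructions. Both can be stated in the ring $\F_q[t]$, with $q$ fixed and
$\deg f$ tending to infinity. In this setting Sawin and Shusterman \cite{SS}
proved them when $q$ is a large power of an \textit{odd} prime $p$: the
$k$-point Chowla conjecture for $q>p^2k^2e^2$, and the twin prime conjecture for
$q>685090\,p^2$.

Their argument starts from Pellet's formula, which expresses the M\"obius
function $\mu(f)$ through the quadratic character of the discriminant of $f$. By
quadratic reciprocity, $\mu$ becomes a shifted Dirichlet character on the
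polynomials with a given derivative. A finite field of characteristic two has no
quadratic multiplicative character, and so these fields are left out.

The theory of the Weil representation meets a similar difficulty. There,
Gurevich and Hadani \cite{GH} overcome it by lifting to the Witt vectors of
length two and working with Gauss sums of symmetric forms over $\Z/4\Z$. One may
ask what the same device says about the M\"obius function.

\subsection{Main results}

Throughout, $q=2^d$. We write $\M_n$ for the set of monic polynomials of degree
$n$ in $\F_q[t]$, and $|f|=q^{\deg f}$. A \textit{prime}, always denoted by $P$,
is a monic irreducible polynomial.

\subsubsection{Correlations of the M\"obius function}

The first result places no condition on the size of the field.

\begin{theorem}\label{chowla_thm}
Let $q$ be any power of two. For every non-zero $h\in\F_q[t]$,
\begin{equation*}
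\sum_{f\in\M_n}\mu(f)\mu(f+h)\ll_q |h|^{8}\,q^{0.99n}.
\end{equation*}
More generally, for fixed $h\neq0$ and fixed distinct
$e_1,\dots,e_k\in\F_q[t]$,
\begin{equation*}
\sum_{f\in\M_n}\mu(f+he_1^4)\cdots\mu(f+he_k^4)\ll q^{0.99n}.
\end{equation*}
\end{theorem}

\subsubsection{Twin primes}

For $h\neq 0$ consider the singular series
\begin{equation*}
\mathfrak{S}(h)=\prod_{P\mid h}\Bigl(1-\frac1{|P|}\Bigr)^{-1}
\prod_{P\nmid h}\Bigl(1-\frac1{(|P|-1)^2}\Bigr),
\end{equation*}
which is positive when $q>2$.

\begin{theorem}\label{twin_thm}
There is an absolute constant $q_0$ with the following property. For every power
of two $q\geq q_0$ there is $\delta>0$ such that, for every non-zero
$h\in\F_q[t]$,
\begin{equation*}
\#\{f\in\M_n: f\text{ and }f+h\text{ are prime}\}
=\mathfrak{S}(h)\frac{q^n}{n^2}+O_{q,h}\bigl(q^{(1-\delta)n}\bigr).
\end{equation*}
\end{theorem}

Theorem \ref{chowla_thm} uses nothing deeper than the Riemann hypothesis for
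curves. Theorem \ref{twin_thm} also uses Sawin's theorem on squarefree
progressions \cite{Sa}, and this is the only reason that $q$ must be large. We do
not obtain twin primes for small $q$. For $k\geq3$ we do not treat shifts other
than those displayed above.

The next two subsections describe the method.

\subsection{The M\"obius function as a Gauss sum}

If $x$ lies in a field of characteristic two and $\wt x$ is a lift of $x$ modulo
$4$, then $\wt x^{\,2}$ depends only on $x$. This is how the quadratic functions
of \cite{GH} arise. We apply it to the residue of $\wt x^{\,2}\,d\wt F/\wt F$,
where $F$ is a polynomial, and obtain a Gauss sum $\gamma_v(F)$ at every place
$v$ of $\F_q(t)$. The product of these sums is $1$. Each simple prime factor of
$F$ contributes a minus sign, and the remaining contributions come from infinity
and from the zeros of $F'$.

In characteristic two the derivative is a square, $F'=B^2$. Suppose, for
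simplicity, that $F$ is monic and squarefree of odd degree $n$ and that $B$ is
squarefree. The outcome is then
\begin{equation}\label{intro_eq}
\mu(F)=\pm\prod_{P\mid B}\psi_P\left(\frac{(F^{[2]})^3}{(F^{[3]})^2\,F}\right).
\end{equation}
Here $F^{[j]}$ is the $j$th Hasse derivative, $\psi_P(x)=(-1)^{\tr x}$ is the
standard additive character of $\F_q[t]/P$, and the sign depends only on $q$ and
$n$.

\subsection{Averaging over the modulus}

Adding a fourth power to $F$ changes none of $B$, $F^{[2]}$, $F^{[3]}$. Along
such shifts, (\ref{intro_eq}) is therefore a Kloosterman phase $c/x$ modulo $B$.
We average over the shifts and apply H\"older's inequality with exponent six.

There are about $|B|$ polynomials $F$ with a given $B$, and the off-diagonal
complete sums over $(c,x)$ also have size about $|B|$. Thus, for a single $B$,
the argument just fails. However, these complete sums are multiplicative in $B$,
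and their values at primes are governed by the number of points on a curve. For
most shifts the curve is absolutely irreducible, so the sum over $B$ cancels.

\subsection{Earlier work}

In the limit $q\to\infty$ with $n$ fixed, the two conjectures are theorems of
Carmon and Rudnick \cite{CR} and Bary-Soroker \cite{BS} for odd $q$, and of
Carmon \cite{Ca} for even $q$. For fixed $q>2$, Hall \cite{Ha} and Pollack
\cite{Po} constructed infinitely many twin primes with a constant difference, and
\cite{CHLPT} obtains further differences from the Maynard--Tao sieve. These
methods do not give an asymptotic formula. Klurman, Mangerel and Ter\"av\"ainen
\cite{KMT} proved the two-point Chowla conjecture for fixed $q$ after an
additional average over the degree.

The study of $\mu$ in characteristic two by lifting goes back to Swan \cite{Sw},
who worked modulo $8$. The closest predecessor of (\ref{intro_eq}) is the work of
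Conrad, Conrad and Gross \cite{CCG}, who used Swan's theorem and residues to
prove periodicity properties of $\mu$ along polynomials in a fourth power. Our
quadratic function is an instance of Witt's residue symbol \cite{Wi}, and the
product formula is an instance of Weil's \cite{We}. We give a direct proof of the
case that we need. From \cite{SS} we take the idea of fixing the derivative, and
the passage from M\"obius correlations to twin primes. Shifting a sum before
taking a high moment is the method of Burgess \cite{Bu}.

\subsection{Structure of the paper}

\begin{itemize}
\item In Section \ref{index_sec} we define the local index $\gamma_v$ and compute it.
\item In Section \ref{rec_sec} we prove the product formula and deduce the general
form of (\ref{intro_eq}), which is Theorem \ref{phase_thm}.
\item In Section \ref{corr_sec} we reduce Theorem \ref{chowla_thm} to a sixth
moment estimate, Theorem \ref{moment_thm}.
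\item In Section \ref{moment_sec} we prove that estimate.
\item In Section \ref{twin_sec} we prove Theorem \ref{twin_thm}.
\item Appendix \ref{proofs_sec} contains the proofs of the auxiliary statements.
\end{itemize}

\section{The local index\label{index_sec}}

\subsection{General setting}

\subsubsection{Lifts}

For a finite field $\F$ of characteristic two, let $W_2(\F)$ be its ring of Witt
vectors of length two. It is a free $\Z/4\Z$-module, and $W_2(\F)/2=\F$. A tilde
denotes an arbitrary lift. Using the traces to $\F_2$ and to $\Z/4\Z$, put
\begin{equation*}
\psi(x)=(-1)^{\tr x}\quad(x\in\F),\qquad \Psi(z)=i^{\tr z}\quad(z\in W_2(\F)).
\end{equation*}
Then $\Psi(2\wt x)=\psi(x)$ and $\psi(x^2)=\psi(x)$. We write
$\zeta=(1+i)/\sqrt2$.

\subsubsection{Places}

Let $K=\F_q(t)$. A place $v$ of $K$ has a residue field $\F_v$, with characters
$\psi_v$ and $\Psi_v$ as above, and we put $R_v=W_2(\F_v)$. We identify the
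completion $K_v$ with $\F_v((\tau))$. At a prime $P$ we do so by $t=\beta+\tau$,
where $\beta$ is the class of $t$ in $\F_P$, and at infinity by $t=1/\tau$. Let
$\OO_v=\F_v[[\tau]]$. The valuation is also denoted by $v$, and
$v(\phi\,d\tau)=v(\phi)$. A series in $R_v((\tau))$ is invertible as soon as it
is non-zero modulo $2$.

\subsubsection{Conventions}

Hasse derivatives are defined by $F(t+\tau)=\sum_jF^{[j]}(t)\tau^j$. The function
$\mu$ ignores constant factors, and it vanishes at $0$ and at rational functions
which are not polynomials. We always write $X=q^n$. Implied constants may depend
on $q$, on the number $k$ of shifts, and on an arbitrarily small $\epsilon>0$,
whose value may change from line to line. We often use the \textit{divisor
bound}: if $f\neq0$ has degree $O(n)$, then the number of divisors of $f$ is
$O(X^\epsilon)$, and so is $\prod_{P\mid f}a$ for any fixed $a\geq 1$.

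\subsection{Gauss sums}

A \textit{quadratic function} on a finite abelian group $A$ is a map
$Q:A\to\{\pm1,\pm i\}$ for which $\langle x,y\rangle=Q(x+y)/(Q(x)Q(y))$ is a
character in each variable. If this pairing is non-degenerate we put
\begin{equation*}
G(A)=|A|^{-1/2}\sum_{x\in A}Q(x).
\end{equation*}

\begin{lemma}\label{gauss_lemma}
We have $|G(A)|=1$. If $Q=1$ on a subgroup $I$, then $Q$ descends to $I^\perp/I$
and $G(A)=G(I^\perp/I)$.
\end{lemma}

The next lemma is a Hasse--Davenport relation. Its leading minus sign is the
source of the M\"obius function.

\begin{lemma}\label{HD_lemma}
If $|\F|=2^j$, then $|\F|^{-1/2}\sum_{x\in\F}\Psi(\wt x^{\,2})=-(-\zeta)^j$.
\end{lemma}

Both lemmas are proved in Appendix \ref{proofs_sec}.

\subsection{The index of a local function}

Let $g\in K_v^\times$ satisfy $dg\neq0$, and put $r=r_v=v(dg/g)$, so that
$r\geq-1$. For $x\in K_v$ choose lifts $\wt x,\wt g\in R_v((\tau))$ and define
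\begin{equation*}
Q_v(x)=\Psi_v\bigl(\Res\ \wt x^{\,2}\,d\wt g/\wt g\bigr).
\end{equation*}

\begin{lemma}\label{local_lemma}
The function $Q_v$ is independent of the lifts. It induces a non-degenerate
quadratic function on $A_v=\tau^{-r-1}\OO_v/\tau\OO_v$, with pairing
$\psi_v(\Res\,xy\,dg/g)$. If $v(g)=0$, then $Q_v=1$ on $\OO_v$.
\end{lemma}

\begin{definition}
The \underline{local index} of $g$ is $\gamma_v(g)=G(A_v)$.
\end{definition}

\begin{proposition}\label{index_prop}
The local index has the following properties.
\begin{enumerate}
\item If $v(g)=1$, then $\gamma_v(g)=-(-\zeta)^{d\deg v}$.
\item If $g=g_0+g_2\tau^2+g_3\tau^3+\cdots$ with $g_0g_3\neq0$, then
\begin{equation*}
\gamma_v(g)=\psi_v\bigl(g_2^3/(g_3^2g_0)\bigr).
\end{equation*}
\item If $v(y)\geq2r+3$, then $\gamma_v(g(1+y))=\gamma_v(g)$.
\end{enumerate}
\end{proposition}

The lemma and the proposition are proved in Appendix \ref{proofs_sec}.

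\section{The reciprocity law\label{rec_sec}}

\subsection{The product formula}

Let $\wt K$ be the ring of fractions $a/b$ with $a,b\in W_2(\F_q)[t]$ and
$b\not\equiv0\bmod2$. Every element of $K$ lifts to $\wt K$. We map $\wt K$ to
$R_v((\tau))$ by $t=[\beta]+\tau$ at a prime, where $[\beta]$ is the
Teichm\"uller lift, and by $t=1/\tau$ at infinity.

\begin{lemma}\label{residue_lemma}
For every $\phi\in\wt K$ we have $\prod_v\Psi_v(\Res_v\phi\,dt)=1$.
\end{lemma}

The proof is given in Appendix \ref{proofs_sec}.

\begin{theorem}[Product formula]\label{product_thm}
Let $F\in\F_q[t]$ with $F'\neq0$. Let $S$ be a finite set of places which
contains $\infty$ and all primes dividing $FF'$. Then
$\prod_{v\in S}\gamma_v(F)=1$.
\end{theorem}

\begin{proof}
Put $s=\sum_{v\in S}\deg v$. The divisor of $dF/F$ is supported on $S$ and has
degree $-2$. Hence $A=\bigoplus_{v\in S}A_v$ has dimension $2s-2$ over $\F_q$.
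Give it the quadratic function $Q=\prod_{v\in S}Q_v$, so that
$G(A)=\prod_{v\in S}\gamma_v(F)$.

Let $I\subset K$ be the space of functions whose poles are bounded by the
effective divisor $\sum_{v\in S}(r_v+1)v$. This divisor has degree $s-2$, so
$\dim I=s-1$. The natural map $I\to A$ is injective, because a function without
poles which vanishes at infinity is zero.

If $x\in I$ and $v\notin S$, then $Q_v(x)=1$ by Lemma \ref{local_lemma}. Applying
Lemma \ref{residue_lemma} to $\wt x^{\,2}\,d\wt F/\wt F$ we get $Q(x)=1$. Thus
$I\subset I^\perp$, and the dimensions show that $I=I^\perp$. Lemma
\ref{gauss_lemma} gives $G(A)=1$.
\end{proof}

\subsection{The M\"obius function as a Kloosterman phase}

For a squarefree monic polynomial $C$ and residues $c,x$ modulo $C$, put
\begin{equation*}
E_C(c,x)=\prod_{P\mid C}\psi_P(c/x)\quad\text{if }(x,C)=1,\qquad
E_C(c,x)=0\quad\text{otherwise.}
\end{equation*}

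Fix a monic polynomial $D$. For $F\neq 0$, let $\mu_D(F)$ be the value of $\mu$
on the part of $F$ prime to $D$, and let $\mu_D(0)=0$.

Let $F\in\M_n$ with $F'\neq0$. Since $F'\in\F_q[t^2]$, there is a unique $B$ with
$F'=B^2$. Write
\begin{equation}\label{split_eq}
B=B_0B_1,\qquad B_1=\prod_{P\nmid D,\ v_P(B)=1}P.
\end{equation}
At a root $\beta$ of $B_1$ the series
$F'=F^{[1]}(\beta)+F^{[3]}(\beta)\tau^2+\cdots$ vanishes to order exactly two. So
$F^{[3]}$ is invertible modulo $B_1$, and we can define
\begin{equation*}
c(F)=(F^{[2]})^3/(F^{[3]})^2\bmod B_1.
\end{equation*}

\begin{theorem}\label{phase_thm}
There is a complex number $\kappa(F)$ with $|\kappa(F)|\leq1$ such that
\begin{equation*}
\mu_D(F+u^4)=\kappa(F)\,E_{B_1}\bigl(c(F),F+u^4\bigr)
\end{equation*}
for every $u\in\F_q[t]$ satisfying $DB_0^2\mid u$ and $|u|\leq|B|X^{-1/4}$.
\end{theorem}

\begin{proof}
Let $T$ consist of $\infty$ and the primes dividing $DB_0$. Let $F^*$ be the part
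of $F$ prime to $DB_0$, and put
\begin{equation*}
\kappa(F)=(-\zeta)^{d\deg F^*}\prod_{v\in T}\gamma_v(F)
\prod_{P\mid B_0,\ P\nmid D}\mu\bigl(P^{v_P(F)}\bigr).
\end{equation*}

First we treat $u=0$. A prime factor of $F$ is repeated if and only if it divides
$B$. Hence both sides vanish when $(F,B_1)\neq1$. Otherwise $F^*$ is squarefree.
Apply Theorem \ref{product_thm} with $S=T\cup\{P:P\mid F^*B_1\}$. Parts (1) and
(2) of Proposition \ref{index_prop} give
\begin{equation*}
1=\prod_{v\in T}\gamma_v(F)\cdot\mu(F^*)(-\zeta)^{d\deg F^*}\cdot E_{B_1}(c(F),F).
\end{equation*}
Since $\mu(F^*)=\pm1$, this yields $\mu_D(F)=\kappa(F)E_{B_1}(c(F),F)$.

Now let $u$ be arbitrary. At a finite place $v\in T$ we have $r_v=2v(B)-v(F)$ and
$v(u)\geq v(B)+1$. At infinity we have $r_v=n-2\deg B-2$ and
$\deg u\leq\deg B-n/4$. In both cases
\begin{equation*}
v(u^4/F)\geq2r_v+4>0.
\end{equation*}
Hence $F+u^4\in\M_n$, and it has the same valuation as $F$ at every $v\in T$. By
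Proposition \ref{index_prop}(3) it also has the same index there. Its first three
Hasse derivatives are those of $F$. Therefore $\kappa(F+u^4)=\kappa(F)$ and
$c(F+u^4)=c(F)$, and we apply the first case to $F+u^4$.
\end{proof}

Formula (\ref{intro_eq}) is the case $D=1$, $u=0$. Indeed, for odd $n$ we have
$A_\infty=\F_q$ and $Q_\infty(x)=\Psi(-n\wt x^{\,2})$, so $\gamma_\infty(F)$
depends only on $q$ and $n$.

\section{Correlations of the M\"obius function\label{corr_sec}}

\subsection{The uniform estimate}

The application to twin primes needs control of congruence conditions, so we
prove a weighted statement.

\begin{theorem}\label{weighted_thm}
Let $D$ be monic. Let $e_1,\dots,e_k$ be distinct polynomials with
$|e_j|\leq|D|$ and $e_j-e_{j'}\mid D$ for $j\neq j'$. Let $\theta$ be a function
on $\F_q[t]/D$ with $|\theta|\leq1$. Then
\begin{equation*}
\sum_{F\in\M_n}\theta(F)\prod_{j=1}^k\mu_D(F+e_j^4)\ll|D|\,X^{0.99}.
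\end{equation*}
\end{theorem}

The proof occupies Subsection \ref{weighted_sub}.

\begin{corollary}\label{forms_cor}
Let $h,N_1,\dots,N_k$ be monic and let $e_1,\dots,e_k$ be distinct. Let $D_0$ be
a monic multiple of $h$ and of all $h(e_j-e_{j'})$ with $j\neq j'$, such that
$|he_j|\leq|D_0|$ for all $j$. Then
\begin{equation*}
\sum_{f\in\M_n}\prod_{j=1}^k\mu\Bigl(\frac{f+he_j^4}{N_j}\Bigr)
\ll|D_0|^8\,|N_1\cdots N_k|^3\,X^{0.99}.
\end{equation*}
\end{corollary}

The deduction is given in Appendix \ref{proofs_sec}.

Theorem \ref{chowla_thm} is the case $N_j=1$. The leading coefficient of $h$ is a
fourth power in $\F_q$, so it can be absorbed in the $e_j$. For the two-point sum
the $e_j$ are constants, and we may take $|D_0|=|h|$.

\subsection{Short Kloosterman sums}

Let $U\neq0$ be a polynomial divisible by all $e_j-e_{j'}$ with $j\neq j'$, and
let $V=q^L$ for an integer $L$. Consider the real numbers
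\begin{equation*}
S_C(c,x)=\frac1V\sum_{\deg b<L}\ \prod_{j=1}^kE_C\bigl(c,x+(Ub+e_j)^4\bigr).
\end{equation*}
Let $\mathcal{C}_m$ be the set of squarefree $C\in\M_m$ which are prime to $U$.

\begin{theorem}[The sixth moment]\label{moment_thm}
Suppose that $m$, $\deg U$ and all $\deg e_j$ are at most $n$, and that
$n/10\leq L\leq n$. Then
\begin{equation*}
\sum_{C\in\mathcal{C}_m}\ \sum_{c,x\bmod C}\frac{S_C(c,x)^6}{|(c,C)|}
\ll q^{2m}X^\epsilon\Bigl(\frac{q^m}{V^3}+\frac1{V^{1/2}}+\frac{V^{1/2}}{q^{m/2}}\Bigr).
\end{equation*}
\end{theorem}

We assume this theorem for now and prove it in Section \ref{moment_sec}.

\subsection{Proof of Theorem \ref{weighted_thm}\label{weighted_sub}}

We may suppose that $n$ is large and that $|D|\leq X^{0.01}$, since otherwise the
trivial bound suffices. Then every $F+e_j^4$ lies in $\M_n$.

Partition $\M_n$ into the sets $\mathcal{F}_B=\{F\in\M_n:F'=B^2\}$, where
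$|B|<X^{1/2}$. If $\mathcal{F}_B$ contains a polynomial $F_*$, then
\begin{equation}\label{param_eq}
\mathcal{F}_B=\{F_*+y_0^4+t^2y_1^4:\ 4\deg y_0<n,\ 4\deg y_1+2<n\}.
\end{equation}
In particular $|\mathcal{F}_B|\ll X^{1/2}$.

\subsubsection{Removing the exceptional derivatives}

In (\ref{split_eq}), the factor $B_0$ is a divisor of $D$ times a square times a
cube. So there are $O(X^\epsilon Y^{1/2})$ possible $B_0$ with $|B_0|\leq Y$. The
polynomials $F$ with $B=0$ or with $|B_1|<X^{23/48}$ therefore number
\begin{equation*}
\ll X^{1/2+\epsilon}\sum_{|B_1|<X^{23/48}}\bigl(X^{1/2}/|B_1|\bigr)^{1/2}
\ll X^{95/96+\epsilon},
\end{equation*}
which is acceptable. From now on $|B_1|\geq X^{23/48}$, and hence
$|B_0|\leq X^{1/48}$.

\subsubsection{Shifting}

Fix $B_0$ and $m=\deg B_1$. Put $U=DB_0^2$ and $L=\lfloor0.19n\rfloor$. Then
$B_1\in\mathcal{C}_m$, and
\begin{equation*}
|U|V\leq|B_0|X^{0.01+1/48+0.19}\leq|B_0|X^{11/48}\leq|B|X^{-1/4}.
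\end{equation*}
For $\deg b<L$, the translation $F\mapsto F+(Ub)^4$ preserves both
$\mathcal{F}_B$ and $\theta$. Average over $b$, and apply Theorem \ref{phase_thm}
to each polynomial $F+e_j^4$. These polynomials all have the same $B$ and the
same $c(F)$. We obtain
\begin{equation}\label{shift_eq}
\Bigl|\sum_{F\in\mathcal{F}_B}\theta(F)\prod_j\mu_D(F+e_j^4)\Bigr|
\leq\sum_{F\in\mathcal{F}_B}\bigl|S_{B_1}(c(F),F)\bigr|.
\end{equation}

\subsubsection{Completing}

In the coordinates (\ref{param_eq}) we have $F^{[2]}=F_*^{[2]}+y_1^4$ and
$F^{[3]}=F_*^{[3]}$. Taking fourth powers is a bijection modulo $B_1$, and
$\deg B_1>n/4$. Hence $c(F)$ determines $y_1$ up to $\prod_{P\mid B_1}3$ choices,
and then $F\bmod B_1$ determines $y_0$. So the map
\begin{equation*}
\mathcal{F}_B\to(\F_q[t]/B_1)^2,\qquad F\mapsto(c(F),F),
\end{equation*}
has fibers of size $O(X^\epsilon)$. Moreover, for a divisor $C$ of $B_1$, the
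condition $C\mid c(F)$ confines $y_1$ to one class modulo $C$. Therefore
\begin{equation*}
\sum_{F\in\mathcal{F}_B}|(c(F),B_1)|^{1/5}
\ll X^{1/4}\sum_{C\mid B_1}|C|^{1/5}\Bigl(\frac{X^{1/4}}{|C|}+1\Bigr)
\ll X^{1/2+\epsilon}.
\end{equation*}

Since $X^{23/48}\leq q^m\leq X^{1/2}$, the bracket in Theorem \ref{moment_thm} is
$O(X^{-0.07})$. We sum (\ref{shift_eq}) over $B_1$ and apply H\"older's
inequality with exponents $6/5$ and $6$. The result is
\begin{align*}
&\ll X^\epsilon\bigl(q^mX^{1/2}\bigr)^{5/6}
\Bigl(\sum_{C\in\mathcal{C}_m}\sum_{c,x\bmod C}\frac{S_C(c,x)^6}{|(c,C)|}\Bigr)^{1/6}\\
&\ll X^\epsilon\bigl(q^mX^{1/2}\bigr)^{5/6}\bigl(q^{2m}X^{-0.07}\bigr)^{1/6}
\ \leq\ \frac{X^{1-7/600+\epsilon}}{|B_0|},
\end{align*}
where the last step uses $q^m\leq X^{1/2}/|B_0|$. The sum over $m$ and $B_0$
costs a factor $O(n^2)$. Since $7/600>0.01$, the theorem follows. \qed

\section{The sixth moment\label{moment_sec}}

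This section proves Theorem \ref{moment_thm}. We may suppose that $n$ is large.

\subsection{Local factors}

Let $\mathbf{b}=(b_1,\dots,b_6)$ be a uniformly random tuple of polynomials of
degree less than $L$. Attach to it the $6k$ polynomials $z_{aj}=Ub_a+e_j$, where
$1\leq a\leq 6$ and $1\leq j\leq k$, and let $\Delta$ be the product of their
pairwise differences. Put
\begin{equation*}
\Pi(x)=\prod_{a,j}(x+z_{aj}).
\end{equation*}
In characteristic two we have $\partial\Pi/\partial x=H(x^2)$ for a polynomial
$H\in\F_q[t][y]$. Here $\deg_yH<3k$, while $\deg_tH$ and $\deg\Delta$ are $O(n)$.

For a squarefree monic $C$ define
\begin{equation*}
\sigma(C)=\frac1{|C|}\sum_{c,x\bmod C}\frac1{|(c,C)|}\prod_{a,j}E_C(c,x+z_{aj}).
\end{equation*}
This function is multiplicative, by the Chinese remainder theorem. We have
$E_C(c^4,x^4)=E_C(c,x)$. Replacing $(c,x)$ by $(c^4,x^4)$ and expanding the sixth
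power, we find that the sum in Theorem \ref{moment_thm} equals
\begin{equation}\label{expand_eq}
q^m\ \mathbb{E}_{\mathbf b}\sum_{C\in\mathcal{C}_m}\sigma(C).
\end{equation}

At a prime, the product in the definition of $\sigma$ is
$\psi_P(cH(x^2)/\Pi(x))$ when $\Pi(x)\neq0$, and is zero otherwise. Summation
over $c$ gives
\begin{equation}\label{sigma_eq}
\sigma(P)=\sum_{x\in\F_P,\ \Pi(x)\neq0}
\Bigl(\mathbf{1}_{H(x^2)=0}-\frac1{|P|}+\frac1{|P|^2}\Bigr).
\end{equation}
Thus $|\sigma(P)|\leq|P|$ always, and $|\sigma(P)|\leq3k$ if
$H\not\equiv0\bmod P$. Put $\sigma^*(P)=\sigma(P)$ when $P\nmid U$ and
$H\not\equiv0\bmod P$, and put $\sigma^*(P)=0$ for all other primes. When
$H\neq0$, let $\Gamma$ be the product of the primes $P\nmid U$ with
$H\equiv0\bmod P$. Its degree is $O(n)$.

\begin{lemma}\label{degenerate_lemma}
The following estimates hold.
\begin{enumerate}
\item The probability that $H=0$ is $O(V^{-3})$. If $P\nmid U$ and
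$\deg P\leq L$, the probability that $H\equiv0\bmod P$ is $O(|P|^{-3})$.
\item Outside an event of probability $O(X^\epsilon/V)$, we have $\Delta\neq0$,
$H\neq0$ and $|\Gamma|\leq V$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{proofs_sec}.

\subsection{The curve of critical points}

Suppose that $\Delta\neq0$. Let $\nu$ be the number of distinct irreducible
factors of $H$ in $\overline{\F}_q[t,y]$ which involve $y$, counted up to
scalars.

\begin{proposition}\label{primes_prop}
Let $\Delta\neq0$ and $\ell\geq1$. If $\nu=1$, or if $(3k)!$ divides $\ell$, then
\begin{equation*}
\ell\sum_{\deg P=\ell}\sigma^*(P)=(\nu-1)q^\ell+O\bigl(nq^{\ell/2}\bigr).
\end{equation*}
\end{proposition}

We use this formula in two directions. For small $\ell$ the left side can be
averaged over $\mathbf b$, and this determines the typical value of $\nu$.

\begin{proposition}\label{irreducible_prop}
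The probability that $\Delta\neq0$ and $\nu\neq1$ is $O(nV^{-1/2})$.
\end{proposition}

Once $\nu=1$, the formula gives cancellation over the primes of every degree. The
next lemma transfers it to squarefree polynomials.

\begin{lemma}\label{euler_lemma}
Suppose that a function $\alpha$ on primes satisfies $\alpha(P)\ll1$ and
$\sum_{\deg P=\ell}\alpha(P)\ll nq^{\ell/2}$ for all $\ell$. Then, for $m\leq n$,
\begin{equation*}
\sum_{C\in\M_m}\mu(C)^2\prod_{P\mid C}\alpha(P)\ll q^{m/2}X^\epsilon.
\end{equation*}
\end{lemma}

These three statements are proved in Appendix \ref{proofs_sec}.

\subsection{Proof of Theorem \ref{moment_thm}}

We bound $\Sigma=\sum_{C\in\mathcal{C}_m}\sigma(C)$ in three cases.

If $H=0$, then $|\Sigma|\leq q^{2m}$. This case has probability $O(V^{-3})$.

If $H\neq0$, write $C=C_1C_2$ with $C_1=(C,\Gamma)$. Then
\begin{equation}\label{Sigma_eq}
|\Sigma|\leq\sum_{C_1\mid\Gamma,\ \deg C_1\leq m}|C_1|\,
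\Bigl|\sum_{C_2\in\M_{m-\deg C_1}}\mu(C_2)^2\prod_{P\mid C_2}\sigma^*(P)\Bigr|.
\end{equation}
The divisor bound gives $\Sigma\ll q^mX^\epsilon$.

Finally, suppose that $\Delta\neq0$, $|\Gamma|\leq V$ and $\nu=1$. By Lemma
\ref{degenerate_lemma} and Proposition \ref{irreducible_prop}, this holds outside
an event of probability $O(X^\epsilon V^{-1/2})$. By Proposition
\ref{primes_prop} and Lemma \ref{euler_lemma}, the inner sum in (\ref{Sigma_eq})
is $O(X^\epsilon(q^m/|C_1|)^{1/2})$. Hence $\Sigma\ll X^\epsilon(q^mV)^{1/2}$.

Combining the three cases,
\begin{equation*}
\mathbb{E}_{\mathbf b}|\Sigma|\ll X^\epsilon
\bigl(q^{2m}V^{-3}+q^mV^{-1/2}+(q^mV)^{1/2}\bigr).
\end{equation*}
Substitution in (\ref{expand_eq}) proves the theorem. \qed

\section{Twin primes\label{twin_sec}}

\subsection{Squarefree progressions}

Let $\Lambda$ be the von Mangoldt function and $\varphi$ the Euler function of
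$\F_q[t]$. We use the following estimates, which hold in every characteristic.

\begin{theorem}[Sawin \cite{Sa}]\label{sawin_thm}
For every $0<\omega<1$ there is $q_0(\omega)$ such that for every prime power
$q\geq q_0(\omega)$ there is $\delta_0>0$ with the following property. If $M$ is
monic and squarefree, $\deg M\leq\omega n$ and $(a,M)=1$, then
\begin{equation*}
\sum_{\substack{f\in\M_n\\ f\equiv a\bmod M}}\Lambda(f)
=\frac{q^n}{\varphi(M)}+O\Bigl(\frac{q^{(1-\delta_0)n}}{|M|}\Bigr),\qquad
\sum_{\substack{f\in\M_n\\ f\equiv a\bmod M}}\mu(f)
\ll\frac{q^{(1-\delta_0)n}}{|M|}.
\end{equation*}
The implied constants depend only on $q$ and $\omega$.
\end{theorem}

\subsection{Proof of Theorem \ref{twin_thm}}

Put $\eta=10^{-4}$, $\omega=1-\eta$ and $q_0=q_0(\omega)$. Constants may now
depend on $h$, and $n$ is large in terms of $h$. There are $O(X^{1/2})$ proper
prime powers in $\M_n$, so it is enough to show that
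\begin{equation}\label{twin_eq}
\sum_{f\in\M_n}\Lambda(f)\Lambda(f+h)=\mathfrak{S}(h)X+O(X^{1-\delta})
\end{equation}
for some $\delta=\delta(q)>0$. We substitute
\begin{equation}\label{lambda_eq}
\Lambda(f)=-\sum_{MN=f}\mu(M)\deg M,
\end{equation}
where $M$ and $N$ are monic, and split the sum according to $\deg M$.

\subsubsection{The main term}

Consider the terms with $\deg M\leq\omega n$. If $(M,h)\neq1$ and
$\Lambda(f+h)\neq0$, then $f+h$ is a power of a prime dividing $h$. Such terms
contribute $O(X^\epsilon)$. By Theorem \ref{sawin_thm}, the others contribute
\begin{equation}\label{main_eq}
-X\sum_{\substack{\deg M\leq\omega n\\ (M,h)=1}}\frac{\mu(M)\deg M}{\varphi(M)}
+O\bigl(n^2X^{1-\delta_0}\bigr).
\end{equation}
Since $\prod_P(1-z^{\deg P}/|P|)=1-z$, we have
\begin{equation*}
\sum_{(M,h)=1}\frac{\mu(M)}{\varphi(M)}z^{\deg M}=(1-z)J(z),
\end{equation*}
where
\begin{equation*}
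J(z)=\prod_{P\mid h}\Bigl(1-\frac{z^{\deg P}}{|P|}\Bigr)^{-1}
\prod_{P\nmid h}\Bigl(1-\frac{z^{\deg P}}{(|P|-1)(|P|-z^{\deg P})}\Bigr).
\end{equation*}
The function $J$ is holomorphic for $|z|<q$, and $J(1)=\mathfrak{S}(h)$.
Differentiate at $z=1$, and bound the tail by Cauchy's estimate on $|z|=q^{1/2}$.
This shows that the first term of (\ref{main_eq}) is
$\mathfrak{S}(h)X+O(nX^{1-\omega/2})$.

\subsubsection{The remaining terms}

In the remaining terms $\deg N<\eta n$. Apply (\ref{lambda_eq}) to $f+h$ as well.
We have to bound
\begin{equation*}
\sum_{\substack{MN\in\M_n,\ \deg N<\eta n\\ M'N'=MN+h}}\mu(M)\mu(M')\deg M\deg M'.
\end{equation*}

First suppose that $\deg N'<2\eta n$, and fix $N$ and $N'$. The degrees of $M$
and $M'$ are then fixed, and the sum that remains is
\begin{equation*}
\sum_{f\in\M_n}\mu(f/N)\,\mu((f+h)/N').
\end{equation*}
By Corollary \ref{forms_cor} it is $O(|NN'|^3X^{0.99})$. The total over $N$ and
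$N'$ is $O(n^2X^{0.99+12\eta})$.

Now suppose that $\deg N'\geq2\eta n$. Fix $N$ and the squarefree polynomial
$M'$, and sum $\mu(M)$ over the solutions of $MN\equiv h\bmod M'$. There are no
solutions unless $(N,M')\mid h$. In that case the congruence says that
$M\equiv h/N$ modulo $M''=M'/(N,M')$.

Put $h_1=(h,M'')$. Then $h_1\mid M$. If $\mu(M)\neq0$, then $M/h_1$ is prime to
$h_1$ and $\mu(M)=\mu(h_1)\mu(M/h_1)$. Thus our sum is $\mu(h_1)$ times a sum of
$\mu$ over $\varphi(h_1)$ invertible classes modulo $M''$, in degree
$n_1=n-\deg N-\deg h_1$. For large $n$,
\begin{equation*}
\deg M''\leq(1-2\eta)n\leq\omega n_1,\qquad n_1\geq n/2.
\end{equation*}
Theorem \ref{sawin_thm} therefore bounds the sum by
$O(X^{1-\delta_0/2}/|NM'|)$. The total over $N$ and $M'$ is
$O(n^4X^{1-\delta_0/2})$.

This proves (\ref{twin_eq}), and with it the theorem. \qed

\appendix

\section{Proofs of the auxiliary statements\label{proofs_sec}}

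\subsection{Proof of Lemma \ref{gauss_lemma}}

By non-degeneracy,
\begin{equation*}
\Bigl|\sum_xQ(x)\Bigr|^2=\sum_{x,y}Q(x+y)\overline{Q(x)}
=\sum_yQ(y)\sum_x\langle x,y\rangle=|A|.
\end{equation*}
If $Q=1$ on $I$, then $I\subset I^\perp$, and $Q(x+y)=Q(x)\langle x,y\rangle$ for
$y\in I$. So the sum of $Q$ over $x+I$ is $|I|\,Q(x)$ when $x\in I^\perp$, and is
zero otherwise. The claim follows from $|A|=|I|^2\,|I^\perp/I|$. \qed

\subsection{Proof of Lemma \ref{HD_lemma}}

For $f=t^j+a_1t^{j-1}+a_2t^{j-2}+\cdots\in\F_2[t]$, put
\begin{equation*}
p(f)=\wt a_1^{\,2}-2\wt a_2\in\Z/4\Z,\qquad\chi(f)=i^{p(f)},
\end{equation*}
where absent coefficients are zero. Expanding a product shows that $\chi$ is
completely multiplicative. Its sum over the monic polynomials of any degree
$j\geq2$ vanishes, by summation over $a_2$. Hence
$\sum_f\chi(f)z^{\deg f}=1+(1+i)z$. The logarithmic derivative of the Euler
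product gives
\begin{equation*}
\sum_{x\in\F_{2^j}}\chi(f_x)=-(-1-i)^j,
\end{equation*}
where $f_x$ is the characteristic polynomial of multiplication by $x$ on
$\F_{2^j}$. The characteristic polynomial of multiplication by $\wt x$ on
$W_2(\F_{2^j})$ lifts $f_x$. By Newton's identity, $p(f_x)=\tr\wt x^{\,2}$. \qed

\subsection{Proof of Lemma \ref{local_lemma}}

The square $\wt x^{\,2}$ depends only on $x$. Any other lift of $g$ has the form
$\wt g(1+2\wt y)$, and using it adds $2\,d\wt y$ to $d\wt g/\wt g$. This
multiplies $Q_v(x)$ by $\psi_v(\Res\,x^2dy)$, which equals $1$ because
$x^2dy=d(x^2y)$.

The formula for the pairing follows by expanding $(\wt x+\wt y)^2$. Under this
pairing the annihilator of $\tau^j\OO_v$ is $\tau^{-r-j}\OO_v$.

Take $\wt g$ to be $\tau^{v(g)}$ times a unit of $R_v[[\tau]]$. Then
$d\wt g/\wt g$ has at most a simple pole, with residue $v(g)$. So $Q_v=1$ on
$\tau\OO_v$, and $Q_v=1$ on $\OO_v$ when $v(g)=0$. Since $\tau^{-r-1}\OO_v$ and
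$\tau\OO_v$ are the annihilators of each other, $Q_v$ descends to $A_v$ and is
non-degenerate there. \qed

\subsection{Proof of Proposition \ref{index_prop}}

(1) Here $r=-1$, $A_v=\F_v$ and $Q_v(x)=\Psi_v(\wt x^{\,2})$. Apply Lemma
\ref{HD_lemma}.

(2) Here $r=2$. Since $Q_v=1$ on $\OO_v$, Lemma \ref{gauss_lemma} allows us to
compute the Gauss sum on $\tau^{-2}\OO_v/\OO_v$. Put $a_j=g_j/g_0$, and lift $g$
to a power series without a linear term. Modulo $4$,
\begin{equation*}
d\wt g/\wt g=\bigl(2\wt a_2\tau+3\wt a_3\tau^2-2\wt a_2^{\,2}\tau^3
+O(\tau^4)\bigr)d\tau.
\end{equation*}
For $x=x_1\tau^{-1}+x_2\tau^{-2}$ we obtain
\begin{equation*}
Q_v(x)=\psi_v\bigl(a_2x_1^2+a_3x_1x_2+a_2^2x_2^2\bigr)
=\psi_v\bigl(a_2x_1^2+(a_3x_1+a_2)x_2\bigr),
\end{equation*}
where the second equality uses $\psi_v(y^2)=\psi_v(y)$. Summation over $x_2$
forces $x_1=a_2/a_3$. Hence
$\gamma_v(g)=\psi_v(a_2^3/a_3^2)=\psi_v(g_2^3/(g_3^2g_0))$.

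(3) Lift $y$ to $\tau^{2r+3}R_v[[\tau]]$. Multiplying $\wt g$ by $1+\wt y$
changes $d\wt g/\wt g$ by an element of $\tau^{2r+2}R_v[[\tau]]\,d\tau$. Since
$2r+2>r$, the integer $r$ does not change. For $x\in\tau^{-r-1}\OO_v$ the pole of
$\wt x^{\,2}$ has order at most $2r+2$, so $Q_v(x)$ does not change either. \qed

\subsection{Proof of Lemma \ref{residue_lemma}}

Write $\phi=a/b$, and let $\F/\F_q$ be a finite extension which splits
$b\bmod2$. Over $W_2(\F)$ we have $b=b_0+2b_1$, where $b_0$ is a unit times a
product of factors $t-[\beta]$. Then $\phi=a(b_0-2b_1)/b_0^2$.

Distinct Teichm\"uller lifts differ by units. So $\phi$ has a partial fraction
expansion in the functions $t^j$ and $(t-[\beta])^{-j}$. For each of these
functions, the residues of its product with $dt$ add up to zero, the residue at
infinity included. The same therefore holds for $\phi\,dt$. The residues at the
roots of one prime are Galois conjugate, so their sum is the trace of
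$\Res_P\phi\,dt$ to $W_2(\F_q)$. Taking the trace to $\Z/4\Z$ proves the lemma.
\qed

\subsection{Proof of Corollary \ref{forms_cor}}

Put $D=D_0^5(N_1\cdots N_k)^3$ and $F=h^3f$, so that
$F+(he_j)^4=h^3(f+he_j^4)$. Then
\begin{equation*}
\prod_j\mu\Bigl(\frac{f+he_j^4}{N_j}\Bigr)
=\theta(F)\prod_j\mu_D\bigl(F+(he_j)^4\bigr),
\end{equation*}
where
\begin{equation*}
\theta(F)=\prod_j\prod_{P\mid D}\mu\bigl(P^{v_P(f+he_j^4)-v_P(N_j)}\bigr).
\end{equation*}
A factor of $\theta$ is understood to be zero unless its exponent is $0$ or $1$.
Set $\theta(F)=0$ when $h^3\nmid F$. For every $P\mid D$ and every $j$ we have
$v_P(D/h^3)\geq v_P(N_j)+2$. Hence $\theta$ is periodic modulo $D$.

Now apply Theorem \ref{weighted_thm} in degree $n+3\deg h$, with $he_j$ in place
of $e_j$. The resulting bound is $|D|\,(|h|^3X)^{0.99}$, and $|h|\leq|D_0|$. \qed

\subsection{Proof of Lemma \ref{degenerate_lemma}}

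Work either in $K$ or in $\F_P$, where $P\nmid U$. The logarithmic derivative of
$\Pi$ is $\sum_{a,j}1/(x+z_{aj})$. So $H$ vanishes exactly when every value
occurs an even number of times among the $z_{aj}$. For fixed $a$, the $k$ values
$z_{aj}$ are distinct.

(1) If $H$ vanishes, then for each $a$ there are $a'\neq a$ and $j,j'$ with
$U(b_a-b_{a'})=e_{j'}-e_j$. These relations define a graph on six vertices
without isolated vertices, which has at most three components. Hence, after
$O(1)$ choices, at most three entries of $\mathbf b$ determine all the others in
the field under consideration. This gives both estimates, since $\mathbf b$ is
uniformly distributed modulo $P$ when $\deg P\leq L$.

(2) If $\Delta=0$, then at least one such relation holds in $K$. This has
probability $O(1/V)$. Suppose that $\Delta\neq0$, so that $H\neq0$, and fix
$b_1,\dots,b_5$.

Let $P\mid\Gamma$. The $5k$ values $z_{aj}$ with $a\leq5$ cannot be distinct
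modulo $P$, because only $k$ further values are available to pair with them.
Hence $\Gamma$ divides the product of their pairwise differences. This product is
non-zero and independent of $b_6$, so there are $O(X^\epsilon)$ possibilities for
$\Gamma$.

Modulo each $P\mid\Gamma$, the value $z_{61}$ equals one of these $5k$ values. So
$b_6$ lies in one of $\prod_{P\mid\Gamma}5k\ll X^\epsilon$ classes modulo
$\Gamma$. If $|\Gamma|>V$, each class contains at most one admissible $b_6$.
Altogether there are $O(X^\epsilon)$ choices of $b_6$ with $\Delta\neq0$ and
$|\Gamma|>V$. \qed

\subsection{Proof of Proposition \ref{primes_prop}}

Let $Z$ be the union of the $\nu$ plane curves defined by the irreducible factors
of $H$ which involve $y$. Frobenius permutes these curves, and $\nu<3k$. Under
either hypothesis, each of them is therefore defined over $\F_{q^\ell}$.

The closure of each curve in $\mathbb{P}^1\times\mathbb{P}^1$ has bidegree
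$(O(n),O(1))$. So its arithmetic genus is $O(n)$, it has $O(n)$ points at
infinity, and it meets the other curves in $O(n)$ points. An absolutely
irreducible projective curve of arithmetic genus $\pi$ over $\F_{q^\ell}$ has
$q^\ell+1$ rational points, up to an error of at most $2\pi q^{\ell/2}$. This is
Weil's theorem, in the form proved in \cite{AP}. Hence
\begin{equation*}
\#Z(\F_{q^\ell})=\nu q^\ell+O(nq^{\ell/2}).
\end{equation*}

Above each value $t=\beta$ there are fewer than $3k$ points of $Z$. Discard the
$O(q^{\ell/2})$ values $\beta$ which do not generate $\F_{q^\ell}$ over $\F_q$,
and the $O(n)$ roots of $U\Delta$. The remaining values are the roots of the
primes $P\nmid U\Delta$ of degree $\ell$.

Modulo such a prime, $\Pi$ has distinct roots. So $H\not\equiv0$, and $H(x^2)$
has no root in common with $\Pi(x)$. Let $\rho(P)$ be the number of roots of $H$
in $\F_P$. It is also the number of rational points of $Z$ above each root of
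$P$. Therefore
\begin{equation*}
\ell\sum_{\deg P=\ell,\ P\nmid U\Delta}\rho(P)=\nu q^\ell+O(nq^{\ell/2}).
\end{equation*}
Squaring is a bijection of $\F_P$, so (\ref{sigma_eq}) gives
$\sigma^*(P)=\rho(P)-1+O(1/|P|)$ for these primes. There are
$(q^\ell+O(q^{\ell/2}))/\ell$ primes of degree $\ell$. Of these, $O(n/\ell)$
divide $U\Delta$, and $\sigma^*$ is bounded on them. The formula follows. \qed

\subsection{Proof of Proposition \ref{irreducible_prop}}

Let $\ell$ be the largest multiple of $(3k)!$ with $2\ell\leq L$. Then
$q^\ell\gg V^{1/2}$. Consider the random variable
\begin{equation*}
Y=\ell q^{-\ell}\sum_{\deg P=\ell}\sigma^*(P).
\end{equation*}
The summand $\sigma^*(P)$ is bounded and depends only on $\mathbf b\bmod P$.
Since $2\ell\leq L$, the summands are pairwise independent. Hence the variance of
$Y$ is $O(\ell q^{-\ell})$.

To estimate the mean, let $P\nmid U$ have degree $\ell$. For each $x$, the
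residue $x+Ub_a$ is uniform modulo $P$. Thus
\begin{equation*}
\mathbb{E}_{\mathbf b}\,\sigma(P)=\sum_{c\in\F_P}\frac1{|(c,P)|}
\Bigl(\frac1{|P|}\sum_{y\in\F_P}\prod_jE_P(c,y+e_j)\Bigr)^6.
\end{equation*}
The term $c=0$ is at most $1/|P|$. For $c\neq0$, the rational function
$\sum_jc/(y+e_j)$ has exactly $k$ poles, all simple. Weil's bound for additive
character sums of rational functions \cite{MM} shows that the sum over $y$ has
absolute value at most $2k|P|^{1/2}$. So
$\mathbb{E}_{\mathbf b}\,\sigma(P)\ll1/|P|$. By Lemma \ref{degenerate_lemma}(1),
replacing $\sigma$ by $\sigma^*$ changes this mean by $O(|P|^{-2})$. We conclude
that
\begin{equation*}
\mathbb{E}_{\mathbf b}\,Y^2\ll\ell q^{-\ell}\ll nV^{-1/2}.
\end{equation*}

If $\Delta\neq0$ and $\nu\neq1$, Proposition \ref{primes_prop} gives
$|Y|\geq1-O(nq^{-\ell/2})$. Since $L\geq n/10$, this is at least $1/2$ for large
$n$. Chebyshev's inequality finishes the proof. \qed

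\subsection{Proof of Lemma \ref{euler_lemma}}

The sum is the coefficient of $z^m$ in
\begin{equation*}
\Phi(z)=\prod_{\deg P\leq m}\bigl(1+\alpha(P)z^{\deg P}\bigr).
\end{equation*}
Let $0<\epsilon<1/2$ and $|z|=q^{-1/2-\epsilon}$. We have
$|1+w|\leq\exp(\operatorname{Re}w+|w|^2/2)$ for every complex $w$, and
$\sum_P|z|^{2\deg P}\ll1$. Hence $\log|\Phi(z)|$ is at most a constant times
\begin{equation*}
1+\sum_{\ell\geq1}\min\bigl(q^\ell,nq^{\ell/2}\bigr)\,q^{-\ell/2-\epsilon\ell}
\ll n^{1-2\epsilon},
\end{equation*}
where we split the sum at $q^{\ell/2}=n$. Thus $|\Phi(z)|\ll X^\epsilon$ on this
circle. Cauchy's estimate bounds the coefficient by
$O(q^{m/2+\epsilon m}X^\epsilon)$, and $m\leq n$. \qed

\end{document}
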